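\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Dimension of the skein module of a Dehn filling at every slope}
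\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a knot whose exterior has a Kauffman bracket skein module finitely generated over the skein algebra of the boundary, for instance a two-bridge knot. Kitaeff proved that $\dim_{\Q(A)}S(E_K(r))=\dim_\C S_\zeta(E_K(r))$ for almost all slopes $r$ and almost all roots of unity $\zeta$ of order $2N$, $N$ odd. We compute both sides for every such $\zeta$ and every filling with finitely many characters. The right side is the number of characters counted with multiplicity, and the left side exceeds it by an explicit count of ideal points. Equality therefore holds whenever $r$ is not a boundary slope. For $4$-surgery on the figure-eight knot the dimensions are $7$ and $5$, which contradicts the conjectured relation between $S(M)$ and Abouzaid--Manolescu homology. For an arbitrary closed $3$-manifold with finite character variety we prove $\dim_\C S_\zeta(M)=|X(M)|\le\dim_{\Q(A)}S(M)$. This includes Kitaeff's conjecture on central characters.
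\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Kauffman bracket skein module}
All $3$-manifolds are compact, connected and oriented. Given a commutative ring $R$ with a unit $A$, the skein module $S(M,R)$ is generated by the isotopy classes of framed links in $M$, subject to
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(A^2+A^{-2})L.$$
Its formation commutes with base change. We write $S(M)$ when $R=\Q(A)$, and $S_\zeta(M)$ when $R=\C$ and $A=\zeta$. \emph{Throughout, $\zeta$ denotes a primitive $2N$-th root of unity with $N$ odd.}

Let $\chi(M)$ be the $SL_2(\C)$-character scheme, $X(M)$ its set of closed points, and $t_\gamma$ the trace function of a loop $\gamma$. By \cite{Bul97,PS}, sending a knot $\gamma$ to $-t_\gamma$ identifies $S_{-1}(M)$ with $\C[\chi(M)]$. We put $|X(M)|=\dim_\C\C[\chi(M)]$, the number of characters counted with multiplicity.

For closed $M$ the space $S(M)$ is finite dimensional; see \cite{GJS,BD}, and \cite{Bel} for upper bounds. The following interpretation of its dimension goes back to \cite[Section 6.3]{GJS}. We give it in the form found in \cite[Remark 1.2]{DKS} and \cite[Conjecture 1.2]{Kit}.

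\begin{Conj}\label{Conj:HP}
If $M$ is closed, $\dim_{\Q(A)}S(M)$ is the rank of the Abouzaid--Manolescu group $HP^0_\#(M)$ of \cite{AM}.
\end{Conj}

\subsection{Setting}
Let $E_K$ be the exterior of a knot $K$, and $E_K(r)$ its filling of slope $r$. As in \cite{Kit}, we consider the condition
\begin{equation}\label{star}\tag{$\star$}
S(E_K,\Q[A^{\pm1}])\text{ is a finitely generated }S(\partial E_K,\Q[A^{\pm1}])\text{-module.}
\end{equation}
It holds for two-bridge knots \cite[Theorem 2]{Le06}. Our starting point is the following result.

\begin{theorem}[{\cite[Theorem 1.7]{Kit}}]\label{Thm:Kit}
If $K$ satisfies \eqref{star}, then $\dim_{\Q(A)}S(E_K(r))=\dim_\C S_\zeta(E_K(r))$ for almost all $r$ and almost all $\zeta$.
\end{theorem}

Earlier, Detcherry, Kalfagianni and Sikora \cite{DKS} proved $\dim_{\Q(A)}S(M)=|X(M)|$ when $\chi(M)$ is reduced and $S(M,\Q[A^{\pm1}])$ is \emph{tame}, a weakening of finite generation. Reducedness was removed in \cite{FFK} for homology spheres and in \cite{Kit} in general. Kalfagianni \cite[Section 4]{Kal} credits Kitaeff with the same equality for almost all surgeries on a two-bridge knot, and raises the problem of understanding which slopes must be excluded.

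The answer involves the following number. Recall that an ideal point of an affine curve $C$ is a point of its smooth projective model that does not lie over $C$.

\begin{definition}
Suppose that $K$ satisfies \eqref{star} and that $X(E_K(r))$ is finite. Set
$$\iota(r)=\frac12\sum_C m_C\sum_{v\,:\,t_r(v)=2}\ord_v(t_r-2).$$
Here $C$ runs over the one-dimensional components of $X(E_K)$, $m_C$ is the multiplicity of $C$ in $\chi(E_K)$, and $v$ runs over the ideal points of $C$ at which $t_r$ takes the value $2$.
\end{definition}

We will see that $\iota(r)$ is a non-negative integer. It counts the characters of the filling that have escaped to infinity.

\subsection{The results}

\begin{theorem}\label{Thm:Main}
Let $K$ satisfy \eqref{star}. For every slope $r$ such that $X(E_K(r))$ is finite, and for every $\zeta$,
$$\dim_{\Q(A)}S(E_K(r))=\dim_\C S_\zeta(E_K(r))+\iota(r)=|X(E_K(r))|+\iota(r).$$
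\end{theorem}

The proof applies to any $3$-manifold with torus boundary satisfying \eqref{star}. At the remaining slopes $S_\zeta(E_K(r))$ is infinite dimensional \cite[Theorem 2.1]{DKS}. So we know exactly when the equality of Theorem \ref{Thm:Kit} holds.

\begin{corollary}\label{Cor:Slopes}
Let $K$ satisfy \eqref{star}, and let $r$ and $\zeta$ be arbitrary. Then $\dim_{\Q(A)}S(E_K(r))=\dim_\C S_\zeta(E_K(r))$ if and only if $X(E_K(r))$ is finite and $\iota(r)=0$. This is the case whenever $r$ is not a boundary slope. For a two-bridge knot it is the case whenever $r$ is not an even integer.
\end{corollary}

The correction term does occur.

\begin{corollary}\label{Cor:41}
Let $M$ be the $4$-surgery on the figure-eight knot. Then $\chi(M)$ consists of five reduced points, $\dim_\C S_\zeta(M)=5$ for every $\zeta$, and $\dim_{\Q(A)}S(M)=7$. Conjecture \ref{Conj:HP} fails for $M$.
\end{corollary}

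One inequality of Theorem \ref{Thm:Kit} needs neither \eqref{star} nor a Dehn filling, nor tameness.

\begin{theorem}\label{Thm:Closed}
If $M$ is closed and $X(M)$ is finite, then for every $\zeta$,
$$\dim_\C S_\zeta(M)=|X(M)|\le\dim_{\Q(A)}S(M).$$
\end{theorem}

\subsection{Character variety and localized skein modules}
Let $T_N$ be the polynomial with $T_N(z+z^{-1})=z^N+z^{-N}$. Threading links by $T_N$ makes $S_\zeta(M)$ a module over $S_{-1}(M)=\C[\chi(M)]$, naturally with respect to embeddings \cite{BW,Le15}. Write $S_\zeta(M)_{[\rho]}$ for its localization at a character $[\rho]$. When $X(M)$ is finite, $S_\zeta(M)$ is the direct sum of these localizations. We use the following result, proved for irreducible characters in \cite{FFK} and extended in \cite{Kit} with the help of \cite{KK}.

\begin{theorem}[{\cite[Theorem 3.8]{Kit}}]\label{Thm:NonCentral}
Let $M$ be closed with $X(M)$ finite. If $[\rho]$ is not central, then $\dim_\C S_\zeta(M)_{[\rho]}$ is the multiplicity of $[\rho]$ in $\chi(M)$.
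\end{theorem}

We settle the central case, which is \cite[Conjecture 3.12]{Kit}.

\begin{theorem}\label{Thm:Central}
If $M$ is a rational homology sphere and $[\rho]$ is central, then $S_\zeta(M)_{[\rho]}\simeq\C$ for every $\zeta$.
\end{theorem}

The closest earlier statement is in Korinman's preprint \cite{Kor}, which uses stated skein modules and asserts that $S_\zeta(M)$ is a line bundle on $\chi(M)$ when this scheme is reduced. Our proof is different and does not assume reducedness.

Section \ref{Sec:Main} proves Theorem \ref{Thm:Main} and its corollaries, using the equality of Theorem \ref{Thm:Closed} in the last step. Section \ref{Sec:Zeta} proves Theorems \ref{Thm:Central} and \ref{Thm:Closed}, and does not depend on Section \ref{Sec:Main}.

\section{Theorem \ref{Thm:Main}}\label{Sec:Main}
Write $E=E_K$ and assume \eqref{star}. We work over $R=\C[A^{\pm1}][U^{-1}]$, where the non-zero Laurent polynomial $U$ will be replaced by a multiple finitely many times. Slopes are represented by primitive classes in $H_1(\partial E)$.

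\subsection{Dehn filling and the quantum torus}
Let $\cT$ be the $R$-algebra with basis $(e_u)_{u\in H_1(\partial E)}$ and product $e_ue_v=A^{u\cdot v}e_{u+v}$. Let $\sigma$ be the involution $e_u\mapsto e_{-u}$, and put $X_s=-e_s$ for a slope $s$. Frohman and Gelca \cite{FG} identify $S(\partial E,R)$ with $\cT^\sigma$, the curve $s$ corresponding to $-X_s-X_s^{-1}$. Define
$$\cE=\cT\otimes_{\cT^\sigma}S(E,R).$$
This is a finitely generated $\cT$-module with a compatible involution $\sigma$. A superscript ${}^-$ denotes the $(-1)$-eigenspace of $\sigma$.

For generic $A$, the next lemma is closely related to the description of skeins on the torus in \cite{GJV}. We need it at roots of unity as well, so we prove it directly.

\begin{lemma}\label{Lem:Glue}
There is a non-zero $U_0\in\Z[A^{\pm1}]$ such that, if $U_0$ divides $U$, then for every slope $s$,
$$S(E(s),R)\simeq\big(\cE/(X_s-1)\cE\big)^-.$$
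At $A=\zeta$ this isomorphism commutes with the action of $\C[\chi(\partial E)]$.
\end{lemma}

\begin{proof}
Let $V$ be the filling solid torus. We first show that the gluing map
\begin{equation}\label{eq:glue}
S(V,R)\otimes_{\cT^\sigma}S(E,R)\longrightarrow S(E(s),R)
\end{equation}
is an isomorphism. The source is spanned by the elements $\emptyset\otimes L$, and the target is the quotient of $S(E,R)$ by handle slides \cite{Prz}. So it suffices to show that $\emptyset\otimes L$ is invariant under handle slides.

Identify $\partial E$ with $\mathbb{R}^2/(2\Z\times\Z)$ so that $s=(0,1)$, and let $\lambda_j$ be the curve of class $(2,j)$. For $v\in\Z^2$ primitive with odd first coordinate, let $\alpha_v$ be the projection of the segment from $0$ to $v$. We view it as an arc in a collar of $\partial E$, with endpoints $(0,0)$ and $(1,0)$ on the inner boundary. In the three products below, a straight curve $u$ can be placed so as to cross $\alpha_v$ once. For suitably oriented coordinates, resolving the crossing gives
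$$u\,\alpha_v=A^{\epsilon}\alpha_{v+u}+A^{-\epsilon}\alpha_{v-u},\qquad\epsilon=\operatorname{sign}\det(u,v),$$
with the induced framings.

Let $\tau$ be the Dehn twist along the vertical circle through $(\frac12,0)$ that sends $\lambda_j$ to $\lambda_{j+1}$. Frame $\beta_0=\alpha_{(1,0)}$, and put $\beta_k=\tau^k\beta_0$, a framed copy of $\alpha_{(1,k)}$. Let $a=\alpha_{(-1,0)}$, $b=\alpha_{(-1,-1)}$ and $w=\alpha_{(-3,-1)}$. Choosing the framings of $a$, $w$ and $b$ in turn, we get
$$s\,\beta_k=A^{-1}\beta_{k+1}+A\beta_{k-1},\qquad
\lambda_1a=A\beta_1+A^{-1}w,\qquad
\lambda_0b=A^{-1}\kappa\beta_{-1}+Aw,$$
where $\kappa$ is a fixed integer power of $-A^3$. Eliminate $w$ and apply $\tau^j$, which fixes $a$ and $b$:
\begin{equation}\label{eq:arcs}
A\lambda_{j+1}a-A^{-1}\lambda_jb=A^2\beta_{j+1}-A^{-2}\kappa\beta_{j-1}.
\end{equation}

In the union of $V$ and the collar, $\beta_{j+1}$ is isotopic to $\beta_j$ up to framing. Hence $\beta_{j+1}=c\beta_j$ there, where $c$ is a power of $-A^3$, independent of $j$ because $\tau$ extends over $V$. Since $s$ bounds a disc, $A^{-1}c+Ac^{-1}=-A^2-A^{-2}$, so $c=-A^3$. The same argument gives $\emptyset\cdot\lambda_{j+1}=-A^3\,\emptyset\cdot\lambda_j$ in $S(V,R)$.

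After pulling the link along the band of a handle slide, we may assume that it is $\beta_0\cup L'$ with $L'$ outside the collar, and that the slide relation reads $(\beta_1+A^3\beta_0)\cup L'=0$. Consider the sequence $\xi_k=\emptyset\otimes(\beta_k\cup L')$, and let $t$ be the shift operator. The formula for $s\,\beta_k$ and equation \eqref{eq:arcs} give
$$(t+A^{-1})(t+A^3)\xi=0,\qquad(A^2t^2-A^{-2}\kappa)(t+A^3)\xi=0.$$
Therefore $(1-A^{-2}\kappa)(t+A^3)\xi=0$. Put $U_0=(A^4-1)(1-A^{-2}\kappa)$, which is non-zero because $3\nmid2$. Once $U_0$ is inverted, $(t+A^3)\xi=0$, and \eqref{eq:glue} is an isomorphism.

Now complete $s$ to a basis $(s,s')$. The right $\cT^\sigma$-module $(\cT/(X_s-1)\cT)^-$ has the basis $w_n=(-1)^n(X_{s'}^n-X_{s'}^{-n})$, $n\ge1$, and
$$w_n\,s=-(A^{2n}+A^{-2n})w_n,\qquad w_n\,s'=w_{n+1}+w_{n-1},\qquad w_0=0.$$
These are also the formulas for $s$ and $s'$ on the basis of $S(V,R)$ formed by the Chebyshev polynomials of the second kind in the core. As $A^4-1$ is invertible, $s$ and $s'$ generate $\cT^\sigma$. So the two modules are isomorphic, and the lemma follows from \eqref{eq:glue}. The last assertion holds because threaded boundary curves are central in $\cT$ at $A=\zeta$.
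\end{proof}

From now on $U_0$ divides $U$.

\subsection{The support of \texorpdfstring{$\cE$}{E} at a root of unity}
Fix a slope $r$ with $X(E(r))$ finite, and a slope $\lambda$ with $r\cdot\lambda=1$. Put $X=X_r$ and $Y=X_\lambda$, so that $XY=A^2YX$.

Let $\cZ=\C[x^{\pm1},y^{\pm1}]$, where $x$ and $y$ stand for eigenvalues of $r$ and $\lambda$, and let $\sigma$ invert both. For $s=ar+b\lambda$ put $x_s=x^ay^b$. Then $\C[\chi(\partial E)]=\cZ^\sigma$, with $t_s=x_s+x_s^{-1}$. The quotient map $\pi:(\C^*)^2\to X(\partial E)$ is \'etale away from the four fixed points of $\sigma$.

Setting $A=-1$ in \eqref{star} shows that the restriction $\chi(E)\to\chi(\partial E)$ is finite. Hence
$$\cO=\cZ\otimes_{\cZ^\sigma}\C[\chi(E)]$$
is a finite $\cZ$-module. Let $\Gamma\subset(\C^*)^2$ be its support.

\begin{lemma}\label{Lem:Classical}
Let $s$ be a slope and let $P\in(\C^*)^2$ satisfy $\sigma P\ne P$. Then
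$$\big(\cO/(x_s-1)\big)_P=\big(\cZ\otimes_{\cZ^\sigma}\C[\chi(E(s))]\big)_P.$$
In particular, $X(E(s))$ is finite if and only if $\Gamma\cap\{x_s=1\}$ is finite.
\end{lemma}

\begin{proof}
Both sides vanish unless $x_s(P)=1$. In that case complete $s$ to a basis $(s,s')$, so that $x_{s'}(P)\ne\pm1$. Let $\rho$ be the universal representation of $\pi_1(E)$, with scalars extended from $\cZ^\sigma$ to $\cZ_P$. Since $x_{s'}-x_{s'}^{-1}$ is a unit, we have $\rho(s')=x_{s'}e+x_{s'}^{-1}(1-e)$ for an idempotent matrix $e$ of rank one. The matrix $\rho(s)$ commutes with $e$, so it equals $ce+c'(1-e)$. The traces of $s$ and $s+s'$ force $c=x_s$ and $c'=x_s^{-1}$. Thus the entries of $\rho(s)-1$ generate the ideal $(x_s-1)$. Taking $SL_2$-invariants is exact, which gives the formula. The last assertion follows because restriction to $\partial E$ is finite.
\end{proof}

Thus $\Gamma\cap\{x=1\}$ is finite. It follows that $\Gamma$ and $X(E)$ have dimension at most one, and that $t_r-2$ vanishes identically on no curve of $X(E)$.

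For an irreducible curve $D\subset\Gamma$, let $m_D$ be the length of the $\cZ$-module $\cO$ at the generic point of $D$. Put $i_D=\sum_w\ord_w(x-1)$, where $w$ runs over the ideal points of $D$ with $x(w)=1$ and $y(w)=\infty$.

\begin{lemma}\label{Lem:Iota}
We have $\iota(r)=\sum_Dm_Di_D$.
\end{lemma}

\begin{proof}
Outside finitely many points, $\Spec\cO\to\chi(E)$ is an \'etale double cover. So a curve $\tilde C$ of $\Spec\cO$ lying over $C$ has multiplicity $m_C$, and $m_D=\sum_{\tilde C\to D}m_C\deg(\tilde C/D)$. Therefore
$$\sum_Dm_Di_D=\sum_{\tilde C}m_C\sum_{\tilde w}\ord_{\tilde w}(x-1),$$
where $\tilde w$ runs over the ideal points of $\tilde C$ with $x=1$ and $y=\infty$. Each of these lies over an ideal point $v$ of $C$ with $t_r(v)=2$.

Conversely, above such a point $v$ we have $x=1$. We also have $y\in\{0,\infty\}$, because $\cO$ is finite over $\cZ$. The involution $\sigma$ exchanges these two values. Hence the cover is unramified at $v$, and exactly one point $\tilde w$ above $v$ has $y=\infty$. Finally, $t_r-2=(x-1)^2/x$ gives $\ord_v(t_r-2)=2\ord_{\tilde w}(x-1)$.
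\end{proof}

Suppose that $U(\zeta)\ne0$, and denote specialization at $A=\zeta$ by a subscript. We embed $\cZ$ in the center of $\cT_\zeta$ by $x=X^N$ and $y=Y^N$. For a slope $s=ar+b\lambda$ we get
$$x_s=(-1)^{a+b+ab}e_{Ns}=X_s^N.$$
So $T_N(s)=-x_s-x_s^{-1}$, and the embedding restricts to the threading map on $\cZ^\sigma$. An element of $\cZ^\sigma$ that vanishes in $\C[\chi(E)]$ kills $S_\zeta(E)$, hence also $\cE_\zeta$. Thus $\cE_\zeta$ is a finite $\cZ$-module with support contained in $\Gamma$.

\begin{lemma}\label{Lem:Mult}
The length $n_D$ of $\cE_\zeta$ at the generic point of a curve $D\subset\Gamma$ is $Nm_D$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the finite set formed by the fixed points of $\sigma$, the singular points of $\Gamma$, and the closed associated points of the $\cZ$-modules $\cO$ and $\cE_\zeta$. We first find a slope $s$ with $X(E(s))$ finite and a point $P\in D\setminus\Omega$ with $x_s(P)=1$.

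Say that $x$ is non-constant on $D$; the case of $y$ is symmetric. Take $x_s=x^ay$ with $a$ large. Then $x_s$ is identically $1$ on no curve of $\Gamma$, so $X(E(s))$ is finite. The degree of $x_s$ on the smooth projective model of $D$ tends to infinity with $a$. The form $dx_s/x_s$ has at most simple poles, in a fixed finite set, so its zeros have bounded order. Hence the number of distinct zeros of $x_s-1$ tends to infinity, and $P$ exists.

Let $e$ be the order of vanishing of $x_s-1$ on $D$ at $P$. Since $P\notin\Omega$, the modules $\cO/(x_s-1)$ and $\cE_\zeta/(x_s-1)\cE_\zeta$ have lengths $m_De$ and $n_De$ at $P$ \cite[Lemma A.2.7]{Ful}. By Lemma \ref{Lem:Classical}, $m_De$ is the sum of the multiplicities of the characters of $E(s)$ above $\pi(P)$. None of these characters is central.

The module $\cE_\zeta/(x_s-1)\cE_\zeta$ is the sum of $N$ eigenspaces of $X_s$. They are permuted cyclically and $\cZ$-linearly by $X_{s'}$, where $(s,s')$ is a basis. So $Q=\cE_\zeta/(X_s-1)\cE_\zeta$ has length $n_De/N$ at $P$. By Lemma \ref{Lem:Glue}, the summand of $S_\zeta(E(s))$ above $\pi(P)$ is $(Q_P\oplus Q_{\sigma P})^-\simeq Q_P$. Theorem \ref{Thm:NonCentral} now gives $n_De/N=m_De$.
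\end{proof}

\subsection{The proof of Theorem \ref{Thm:Main}}
We filter $\cE$ by the degree in $Y$, a standard device for holonomic $q$-difference modules \cite{Sab}. It replaces the polygon argument of \cite{Det,Kit} and puts no restriction on the slope.

Let $f_1,\dots,f_n$ generate $S(E,R)$ over $\cT^\sigma$. They are $\sigma$-invariant generators of $\cE$. Put
$$F_k=\sum_{j\le k}\sum_iY^jR[X^{\pm1}]f_i,\qquad\Lambda_k=F_k\cap\sigma F_k.$$
For $k\ge0$ we have $F_k+\sigma F_k=\cE$. This gives an exact sequence of $R[X^{\pm1}]$-modules
\begin{equation}\label{eq:ses}
0\longrightarrow\Lambda_k\longrightarrow\cE\longrightarrow\cE/F_k\oplus\cE/\sigma F_k\longrightarrow0,
\end{equation}
in which $\sigma$ exchanges the last two summands.

\begin{prop}\label{Prop:Filt}
One can choose $k\ge0$ and $U$ so that:
\begin{enumerate}
\item[(a)] each $F_j/F_{j-1}$ is free of finite rank over $R$;
\item[(b)] $(\Lambda_k/(X-1)\Lambda_k)^-$ is free over $R$ of rank $\dim_{\Q(A)}S(E(r))$.
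\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Corollary 1.7]{BD}, every element of $S(E,R)$ is killed by a non-zero element of $S(\partial E,R)$. Take such an annihilator of $f_i$, and multiply it on the left by a power of $Y$ so that its top degree in $Y$ is $0$. Its top coefficient kills the class of $f_i$ in $G=F_0/F_{-1}$. So the finitely generated $R[X^{\pm1}]$-module $G$ is killed by some non-zero $b(X)$. After inverting the extreme coefficients of $b$, it is finitely generated over $R$. After enlarging $U$ again, it is free. Since $F_j/F_{j-1}=Y^jG$, this proves (a).

The module $Y^jG$ is killed by $b(A^{-2j}X)$. Choose $k$ so large that $b(A^{-2j})\ne0$ for all $j>k$. After tensoring with $\C(A)$, the operator $X-1$ is bijective on $F_j/F_{j-1}$ for $j>k$. It is then bijective on $\cE/F_k$ and, by symmetry, on $\cE/\sigma F_k$. By \eqref{eq:ses} and Lemma \ref{Lem:Glue},
$$(\Lambda_k/(X-1)\Lambda_k)^-\otimes_R\C(A)\simeq S(E(r),\C(A)).$$

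It remains to see that $\Lambda_k$ is finitely generated over $R[X^{\pm1}]$ for large $k$, since (b) then follows on enlarging $U$. The ring $\cT$ is Noetherian, so the relations among the $f_i$ are generated by finitely many $\varrho_l\in\cT^n$. Take $k$ so large that all their exponents of $Y$ lie in $[-k,k]$. An element of $\Lambda_k$ has two representatives $u,v\in\cT^n$, with exponents $\le k$ and $\ge-k$ respectively. Write $u-v=\sum_l(c_l+c_l')\varrho_l$, where $c_l$ has exponents $\le0$ and $c'_l$ has exponents $>0$. Then
$$u-\sum_lc_l\varrho_l=v+\sum_lc'_l\varrho_l$$
is a representative with exponents in $[-k,k]$. Hence the $Y^jf_i$ with $|j|\le k$ generate $\Lambda_k$.
\end{proof}

Fix such $k$ and $U$, and fix $\zeta$ with $U(\zeta)\ne0$. Let $\cL_j$ be the image of $F_j$ in $\cE_\zeta$, and put $W_j=\cE_\zeta/\cL_j$. Unlike in the generic case, $X-1$ need not be injective on $W_k$.

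\begin{prop}\label{Prop:Infinity}
The operator $X-1$ is surjective on $W_k$, with kernel of dimension $\iota(r)$. Its kernel on $\cE_\zeta$ is contained in $\cL_k\cap\sigma\cL_k$.
\end{prop}

\begin{proof}
The kernel and cokernel of the central element $x-1$ on $\cE_\zeta$ are $\cT_\zeta$-modules. They are finite dimensional because $\Gamma\cap\{x=1\}$ is finite. So for some $j$, the space $\cL_j$ contains the kernel and surjects onto the cokernel. Multiplying by powers of $Y$ shows that this holds for every $j$, and the same is true of $\sigma\cL_j$. Since $x-1=\prod_{\omega^N=1}(X-\omega)$, this proves the last assertion. It also shows that each $X-\omega$ is surjective on each $W_j$.

Next we compute the kernel of $x-1$ on $W_j$. Put $t=y^{-1}$. Then $\cL=\cL_j$ is a finite module over $\C[x^{\pm1},t]$ without $t$-torsion, and $\cE_\zeta=\cL[t^{-1}]$. The kernel of $x-1$ on $W_j=\cL[t^{-1}]/\cL$ is supported at the point $o=\{x=1,\,t=0\}$, so we may localize there.

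No associated prime of $\cL_o$ contains $t$. Each one therefore corresponds to the closure of a curve $D\subset\Gamma$, and does not contain $x-1$. So $x-1$ is injective on $\cL_o$ and bijective on $\cL_o[t^{-1}]$. By the snake lemma, its kernel on $W_j$ is isomorphic to $\cL_o/(x-1)\cL_o$. By \cite[Lemma A.2.7 and Example 1.2.3]{Ful} and Lemmas \ref{Lem:Mult} and \ref{Lem:Iota}, the dimension of this space is
$$\sum_Dn_Di_D=N\iota(r).$$

This kernel is the direct sum of the kernels of the operators $X-\omega$, $\omega^N=1$. Their dimensions do not depend on $j$, because the operators are surjective and the projection $W_j\to W_{j+1}$ has finite dimensional kernel. Multiplication by $Y$ is an isomorphism $W_j\to W_{j+1}$ that carries the $\omega$-eigenspace of $X$ to the $\zeta^2\omega$-eigenspace. As $\zeta^2$ has order $N$, all $N$ eigenspaces have the same dimension, namely $\iota(r)$.
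\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Proposition \ref{Prop:Filt}(a), the last term of \eqref{eq:ses} is free over $R$. So \eqref{eq:ses} stays exact at $A=\zeta$. Apply the snake lemma to $X-1$, and write $\Lambda=(\Lambda_k)_\zeta$. Proposition \ref{Prop:Infinity} yields an exact sequence
$$0\longrightarrow J\oplus J'\longrightarrow\Lambda/(X-1)\Lambda\longrightarrow\cE_\zeta/(X-1)\cE_\zeta\longrightarrow0,$$
where $J$ and $J'$ are the kernels of $X-1$ on $\cE_\zeta/\cL_k$ and $\cE_\zeta/\sigma\cL_k$. Since $\sigma\circ(X-1)=(X-1)\circ(-X^{-1}\sigma)$, the involution $\sigma$ exchanges the images of $J$ and $J'$. Hence $(J\oplus J')^-$ has dimension $\iota(r)$. Taking $(-1)$-eigenspaces, and using Proposition \ref{Prop:Filt}(b) and Lemma \ref{Lem:Glue}, we obtain
$$\dim_{\Q(A)}S(E(r))=\iota(r)+\dim_\C S_\zeta(E(r))$$
for our choice of $\zeta$. By Theorem \ref{Thm:Closed}, the last dimension equals $|X(E(r))|$ for every $\zeta$.
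\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Slopes}]
The equivalence follows from Theorem \ref{Thm:Main}, since for infinite $X(E(r))$ only $S_\zeta(E(r))$ is infinite dimensional. Suppose that $X(E(r))$ is infinite or that $\iota(r)>0$. Then some curve in $X(E)$ has an ideal point at which $t_r$ is finite. Another peripheral trace has a pole there, because restriction to $\partial E$ is finite. By Culler--Shalen theory, $r$ is a boundary slope \cite[Section 3]{CCGLS}. The boundary slopes of a two-bridge knot are even integers \cite{HT}.
\end{proof}

\subsection{The figure-eight knot}

\begin{proof}[Proof of Corollary \ref{Cor:41}]
Let $a,b$ be the usual meridional generators of the knot group, and put $u=t_a$ and $z=t_{ab^{-1}}$. We use the classical description of $\chi(E)$; see \cite{CCGLS,Le06,DKS}. It is the reduced union of the abelian line $z=2$ and the curve
$$C:\quad u^2(z-1)=z^2+z-1,$$
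on which the longitude has trace $u^4-5u^2+2$. Let $\mu$ and $\ell$ be the eigenvalues of the meridian and the longitude on a common eigenvector. On $C$ we have $\ell+\ell^{-1}=\mu^4+\mu^{-4}-u^2$, that is,
\begin{equation}\label{eq:Apoly}
(\mu^4\ell-1)(\mu^{-4}\ell-1)=-u^2\ell.
\end{equation}

\emph{The characters of $M$.} On $C$, the equation $\mu^4\ell=1$ forces $u=0$. This gives the two points with $z^2+z-1=0$, where $\mu=\pm i$ and $\ell=1$. There $u$ is a local coordinate and both factors on the left of \eqref{eq:Apoly} vanish, so each has a simple zero. By Lemma \ref{Lem:Classical}, these are reduced points of $\chi(M)$. On the abelian line $\ell=1$, and $\mu^4=1$ gives $u\in\{0,\pm2\}$. The point $u=0$ is reduced by the same lemma. The two central points are reduced because $H^1(M;\C)=0$. Thus $|X(M)|=5$.

\emph{The ideal points.} The curve $C$ is a double cover of the $z$-line, branched over $z=1$ and $z=\infty$ among other points. So it has two ideal points, and $u$ has a simple pole at each. Choose the eigenvalue $\mu$ that has a pole. Then $\ell\sim\mu^4$ or $\ell\sim\mu^{-4}$. If the same alternative held at both points, one of $t_4,t_{-4}$ would have no pole and would be identically $2$, contradicting \eqref{eq:Apoly}. So $t_4$ is finite at exactly one ideal point, the one where $\ell\sim\mu^{-4}$. There
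$$\mu^4\ell-1=\frac{u^2\ell}{1-\mu^{-4}\ell}\sim\mu^{-2},$$
and $t_4-2$ vanishes to order $4$. Hence $\iota(4)=2$, and Theorem \ref{Thm:Main} gives the dimensions $5$ and $7$.

\emph{The group $HP^0_\#(M)$.} We have $H^1(M;\operatorname{Ad}\rho)=0$ at the five semisimple representations. For the irreducible ones this is reducedness. For the non-central abelian one it holds because $-1$ is not a root of the Alexander polynomial. The representation scheme is thus a smooth union of five orbits. By \cite{AM}, $HP^0_\#(M)$ is then the sum over the orbits $O$ of the groups $H^{\dim_\C O}(O)$, with coefficients in rank one local systems. The orbits have complex dimension $0$, $2$ or $3$, and retract onto a point, $S^2$ or $\mathbb{R}P^3$ respectively. So the rank of $HP^0_\#(M)$ is at most $5$.
\end{proof}

\section{Dimension of \texorpdfstring{$S_\zeta(M)$}{the skein module at a root of unity}}\label{Sec:Zeta}

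\subsection{Derivations of the skein algebra}
Let $M=H_1\cup_\Sigma H_2$ be a Heegaard splitting of genus $g\ge3$. We use the following known facts.
\begin{enumerate}
\item[(F1)] For any $R$, the modules $S(\Sigma,R)$ and $S(H_i,R)$ are free over $R$, each $S(H_i,R)$ is a quotient of $S(\Sigma,R)$, and $S(M,R)=S(H_1,R)\otimes_{S(\Sigma,R)}S(H_2,R)$ \cite{Prz}.
\item[(F2)] Threading identifies $Z=\C[\chi(\Sigma)]$ with the center of $\cA=S_\zeta(\Sigma)$, and $\cA$ is a finite $Z$-module \cite{FKL}.
\item[(F3)] If $\gamma$ is a non-separating simple curve, the algebra $S(\Sigma,R)$ is generated by knot diagrams meeting $\gamma$ at most once. Indeed, Bullock's generators \cite{Bul99} for $\Sigma$ minus a disc run at most once over each $1$-handle, and we may choose the disc so that the rest of $\gamma$ is a cocore.
\item[(F4)] If $R$ is a domain containing $\frac12$, there are simple curves $\gamma_1,\dots,\gamma_m$ whose ordered monomials $\gamma_1^{k_1}\cdots\gamma_m^{k_m}$ span $S(\Sigma,R)$ \cite[Section 3]{AF}.
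\end{enumerate}
Let $I_i$ be the kernel of $Z\to\C[\chi(H_i)]$. It annihilates $S_\zeta(H_i)$, and (F1) gives $\C[\chi(M)]=Z/(I_1+I_2)$. Let $\fm\subset Z$ be the ideal of the trivial character. The algebra $B=\cA/\fm\cA$ is finite dimensional, and the mapping class group acts on it.

We will show that this action lies inside a connected Lie group, so that the gluing of $H_1$ to $H_2$ can be deformed continuously. The group comes from the derivations of the theory of Poisson orders \cite{BG}, which was applied to skein algebras in \cite{GaJS,KK}.

Let $\tilde Z$ be the preimage of $Z$ in $S(\Sigma,\C[A^{\pm1}])$, and write $\bar f\in Z$ for the image of $f\in\tilde Z$. The formula
$$a\longmapsto\frac{fa-af}{A-\zeta}$$
defines a derivation of $S(\Sigma,\C[A^{\pm1}])$, which induces a derivation $\delta_f$ of $\cA$.

\begin{lemma}\label{Lem:Der}
Every $\C$-linear derivation of $\cA$ preserves $\fm$, and hence acts on $B$.
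\end{lemma}

\begin{proof}
A derivation preserves the center, so it defines a vector field on $\chi(\Sigma)$. Its local flow preserves the singular locus of $X(\Sigma)$, which is the set $(\C^*)^{2g}/(\Z/2)$ of reducible characters (see for instance \cite{BS}). The flow therefore preserves the singular locus of this set, which is the finite set of central characters. So the vector field vanishes at the trivial character.
\end{proof}

Let $\fg$ be the space of derivations of $B$ of the form $\delta_f$. It is a complex Lie algebra, since $[\delta_f,\delta_h]=\delta_{[f,h]/(A-\zeta)}$. The $\delta_f$ with $\bar f=0$ are exactly the inner derivations. Moreover $\delta_1=0$ and $\delta_{fh}=\bar f\delta_h+\bar h\delta_f$. Hence
\begin{equation}\label{eq:inner}
\delta_f\text{ is inner on }B\text{ whenever }\bar f\in\C+\fm^2.
\end{equation}
Let $\cG$ be the connected immersed complex Lie subgroup of $\operatorname{Aut}(B)$ with Lie algebra $\fg$. The next statement is an analogue at $\zeta$ of Tsuji's formula \cite{Tsu} for a Dehn twist as an exponential near $A=-1$.

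\begin{prop}\label{Prop:Twist}
Every mapping class of $\Sigma$ acts on $B$ by an element of $\cG$.
\end{prop}

\begin{proof}
It suffices to treat a Dehn twist $\tau$ along a non-separating curve $\gamma$. Consider the span of the diagrams that meet $\gamma$ once. For the appropriate direction of the twist, left and right multiplication by $\gamma$ act on this span as
$$A\tau+A^{-1}\tau^{-1}\qquad\text{and}\qquad A^{-1}\tau+A\tau^{-1}.$$
So left and right multiplication by $T_N(\gamma)$ act as $A^{\pm N}\tau^N+A^{\mp N}\tau^{-N}$.

Let $B_1\subset B$ be the image of this span. In $B$ we have $T_N(\gamma)=-2$ and $\zeta^N=-1$, whence $(\tau^N-1)^2=0$ on $B_1$. On $B_1$ we also get
$$\delta_{T_N(\gamma)}=-\frac{2N}{\zeta}(\tau^N-\tau^{-N})=-\frac{4N}{\zeta}(\tau^N-1).$$
The unipotent part of $\tau|_{B_1}$ is $1+(\tau^N-1)/N$. It is therefore the restriction of $\exp\delta$, where $\delta=-\frac{\zeta}{4N^2}\delta_{T_N(\gamma)}$.

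Put $\xi=-\zeta$, which has order $N$, and let $\eta$ be the $N$-th root of unity with $\eta^4=\xi$. The roots of $T_N+2$ are the numbers $z_j=-\xi^j-\xi^{-j}$, indexed by $j\in(\Z/N)/\pm$. Let $\varepsilon_j\in B$ be the corresponding spectral idempotents of $\gamma$, and put $\theta=\sum_j\eta^{j^2}\varepsilon_j$. This element is an exponential, so conjugation by $\theta$ belongs to $\cG$.

On the generalized $\xi^j$-eigenspace of $\tau|_{B_1}$, left multiplication by $\gamma$ has the single eigenvalue $z_{j+1}$, and right multiplication has the single eigenvalue $z_{j-1}$. Conjugation by $\theta$ acts there as $\eta^{(j+1)^2-(j-1)^2}=\xi^j$. It is thus the semisimple part of $\tau|_{B_1}$.

The algebra automorphisms $\tau$ and $\operatorname{Ad}\theta\circ\exp\delta$ agree on $B_1$, and both fix the diagrams disjoint from $\gamma$. By (F3) they are equal.
\end{proof}

\subsection{Central characters}

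\begin{proof}[Proof of Theorem \ref{Thm:Central}]
For $\omega\in H^1(M;\Z/2)$, the automorphism $L\mapsto(-1)^{\omega(L)}L$ of $S_\zeta(M)$ exchanges the localizations at the trivial character and at the central character $\omega$, because $T_N$ is odd \cite[Lemma 4.5]{Kor}. So let $[\rho]$ be trivial.

Since $H^1(M;\C)=0$, the representation scheme has zero tangent space at the trivial representation. Hence the local ring of $\chi(M)$ at $[\rho]$ is $\C$. For any Heegaard splitting of $M$ this gives
\begin{equation}\label{eq:transverse}
S_\zeta(M)_{[\rho]}=S_\zeta(M)/\fm S_\zeta(M),\qquad\fm=I_1+I_2+\fm^2.
\end{equation}

Take a Heegaard splitting of $S^3$ of the same genus. Let $P$ and $Q$ be the reductions modulo $\fm$ of the modules $S_\zeta$ of its two handlebodies. They are finite dimensional right and left $B$-modules. For $h\in\cG$ let ${}^hQ$ be $Q$ with $b\in B$ acting as $h(b)$, and put
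$$d(h)=\dim_\C\,P\otimes_B{}^hQ.$$
This is the corank of a matrix depending holomorphically on $h$. As $\cG$ is connected, $d$ attains its minimum on a dense open set.

The manifold $M$ is obtained by regluing with a mapping class $\varphi$, which acts through $\cG$ by Proposition \ref{Prop:Twist}. Its handlebodies $H_1,H_2$ give the modules $P$ and $Q'={}^\varphi Q$, so $\dim S_\zeta(M)_{[\rho]}=d(\varphi)$. We claim that $d$ is constant near $\varphi$. Granting this, $d(\varphi)=\min d$. The same reasoning applies to $S^3$, so $d(\varphi)=d(\mathrm{id})=\dim S_\zeta(S^3)=1$.

To prove the claim, let $\fg_i=\{\delta_f:\bar f\in I_i\}\subset\fg$, where $I_1,I_2$ are the ideals attached to the splitting of $M$. Each $\fg_i$ contains the inner derivations. By \eqref{eq:inner} and \eqref{eq:transverse}, $\fg=\fg_1+\fg_2$.

If $\bar f\in I_2$, then $f$ maps the free module $S(H_2,\C[A^{\pm1}])$ into its multiple by $A-\zeta$. So $\nabla(m)=fm/(A-\zeta)$ is well defined. At $A=\zeta$ it satisfies
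$$\nabla(am)=\delta_f(a)m+a\nabla(m).$$
By Lemma \ref{Lem:Der} it descends to $Q'$, and $\exp\nabla$ is an isomorphism from $Q'$ to ${}^{\exp\delta_f}Q'$. Likewise, if $\bar f\in I_1$, the operator $m\mapsto-mf/(A-\zeta)$ shows that $P$ is isomorphic to its twists by $\exp(\pm\delta_f)$. Twisting one factor of $P\otimes_BQ'$ by an automorphism has the same effect as twisting the other by its inverse. Consequently
$$d(\varphi\,e^{\delta''}e^{\delta'})=d(\varphi)\qquad\text{for all }\delta'\in\fg_1,\ \delta''\in\fg_2.$$
Since $\fg_1+\fg_2=\fg$, these elements fill a neighborhood of $\varphi$ in $\cG$.
\end{proof}

\subsection{The total skein module}
To compare $S_\zeta(M)$ with $S(M)$, we use the fact that a root of unity of order $2p^k$ is congruent to $-1$ modulo a prime above $p$. This way of linking roots of unity is familiar from quantum invariants; see \cite{Hab}.

\begin{proof}[Proof of Theorem \ref{Thm:Closed}]
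Since $X(M)$ is finite, $M$ is a rational homology sphere and its central characters have multiplicity one. Summing Theorems \ref{Thm:NonCentral} and \ref{Thm:Central} over $X(M)$ gives $\dim_\C S_\zeta(M)=|X(M)|$. Call this number $n$.

The skein module of $M$ over $\Z$ at $A=-1$ is a finitely generated commutative ring $O$ \cite{Bul97}, and $O\otimes\Q$ has dimension $n$. Choose links $L_1,\dots,L_n$ forming a basis of $O\otimes\Q$. Expressing $1$, and the products of the $L_j$ with the ring generators, in this basis involves finitely many denominators. So there is an odd prime $p$ such that the $L_j$ span $O\otimes\Z_{(p)}$ over $\Z_{(p)}$.

Let $\zeta$ have order $2N$ with $N=p^k$, $k\ge1$, and let $R=\Z_{(p)}[\zeta]$ with $A=\zeta$. This ring is local, with maximal ideal $(1+\zeta)$ and residue field $\mathbb{F}_p$. We claim that $S(M,R)$ is finitely generated over $R$.

Take $\gamma_1,\dots,\gamma_m$ as in (F4). Each $\gamma_j$ is a root in $O\otimes\Z_{(p)}$ of a monic polynomial $q_j$ over $\Z_{(p)}$. Apply (F1) over $\Z_{(p)}$ at $A=-1$: the element $q_j(\gamma_j)$ of the skein algebra is a sum of two elements vanishing in $H_1$ and in $H_2$ respectively. Their threadings are central in $S(\Sigma,R)$, and kill $S(H_1,R)$ and $S(H_2,R)$ respectively. Indeed this is true over $\C$, and these free $R$-modules embed in their complexifications. Thus $q_j(T_N(\gamma_j))$ is a central element, monic in $\gamma_j$, that kills $S(M,R)$. So the ordered monomials with bounded exponents span $S(M,R)$, which proves the claim.

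Now $S(M,R)\otimes_R\mathbb{F}_p=O\otimes\mathbb{F}_p$ is spanned by the $L_j$. By Nakayama's lemma they span $S(M,R)$, hence $S_\zeta(M)$. As this space has dimension $n$, they are a basis of it.

A linear relation among the $L_j$ in $S(M)$ yields, after multiplication by a non-zero polynomial, a relation $\sum_jc_j(A)L_j=0$ in $S(M,\Q[A^{\pm1}])$. Each $c_j$ vanishes at all roots of unity of order $2p^k$, so $c_j=0$. Therefore $\dim_{\Q(A)}S(M)\ge n$.
\end{proof}

\subsection{Comparison with \texorpdfstring{\cite{Kit} and \cite{DKS}}{earlier work}}
Both papers compare dimensions by writing the skein module, possibly after inverting a polynomial, as a direct sum of cyclic modules. Such a decomposition forces $\dim_{\Q(A)}S(M)\le\dim_\C S_\zeta(M)$ for almost all $\zeta$. By Theorem \ref{Thm:Main}, no such decomposition exists for $E_K(r)$ when $\iota(r)>0$, although the character variety is finite.

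For $p/q$-surgery on the figure-eight knot, \cite{DKS} obtains, for all but finitely many slopes, the dimension
$$\tfrac12\big(|4q+p|+|4q-p|\big)-\delta_{2\nmid p}+1+\lfloor|p|/2\rfloor.$$
The slopes $\pm4$ lie outside the scope of that proof. The expression equals $7$ there, so by Corollary \ref{Cor:41} it still computes $\dim_{\Q(A)}S(M)$, but it no longer counts characters. The two extra dimensions disappear on completing at $A=-1$, since the completed module is generated by five elements. In particular, the example does not contradict versions of Conjecture \ref{Conj:HP} formulated for the completed skein module.

Finally, Theorem \ref{Thm:Main} still assumes \eqref{star}, and we do not decide whether the inequality of Theorem \ref{Thm:Closed} is an equality for every non-Haken manifold. Corollary \ref{Cor:41} shows that a finite and reduced character scheme is not enough.

\end{document}
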